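# The diameter of a distance-regular graph is at most linear in its valency

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bang, Dubickas, Koolen and Moulton proved the Bannai–Ito conjecture: the diameter $D$ of a distance-regular graph of valency $k\ge3$ is bounded by some function of $k$. We prove that $D\le Ck$ for an absolute constant $C$. The hypercubes show that this order of growth is best possible.

## 1. Introduction

Let $\Gamma$ be a distance-regular graph with valency $k\ge 3$, diameter $D$ and intersection numbers $a_i,b_i,c_i$. Its *head* $h$ is the number of indices $i$ with $(c_i,a_i,b_i)=(c_1,a_1,b_1)$.

**Previous results.** Bang, Dubickas, Koolen and Moulton [BDKM] proved that there are only finitely many such graphs for each $k$. They state no explicit bound on $D$. All known examples satisfy $D\le 2k+2$, and finding a good diameter bound in terms of the valency is posed as a problem in [DKT, §18.7]. The quantitative bounds that I know of need either a second parameter or an extra hypothesis.

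* Ivanov [I] proved $D\le 4^kh$. Bang, Hiraki and Koolen [BHK] proved $D=O(k^{1.45}\eta_1)$, where $\eta_1=|\{i:c_i=1\}|$. Hiraki [H] proved $\eta_1\le 2h+2$ when $h\ge2$.
* Terwilliger [T2] proved $D\le 2k/(a_1+2)$ if $\Gamma$ has an induced quadrangle. Chen [C] recently proved $D\le 4k/(a_1+4)$ if $c_2>2$.
* Neumaier and Penjić [NP], Chen and Liu [CL], and Chen [C] bound $D$ in terms of an initial segment of the intersection array, provided that it contains a suitable increase $c_{j+1}>c_j$.

**What is new.** We prove a linear bound with no further hypothesis.

**Theorem 1.** *There is an absolute, effectively computable constant $C$ such that every distance-regular graph of valency $k\ge3$ has diameter $D\le Ck$.*

The $k$-cube has $D=k$, so the theorem is optimal up to the value of $C$, which we do not compute. It follows that $\Gamma$ has at most $k^{O(k)}$ vertices. Since $(b_i)$ and $(c_i)$ are monotone, it also follows that at most $2^{O(k)}$ intersection arrays occur with valency $k$. The proof does not use the main theorem of [BDKM], so it also gives a new proof of the Bannai–Ito conjecture.

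**Method.** Suppose that many consecutive triples $(c_l,a_l,b_l)$ are equal. We show that $\Gamma$ then contains two vertex sets such that all distances between them are equal. A positivity argument shows that these sets are large, while the resolvent of the adjacency matrix shows that they are small. The resulting inequality (Section 3) is the main new tool. Section 4 uses it to prove $D=O(k+h)$. Sections 5 and 6 prove $h=O(k)$.

## 2. Preliminaries

We write $f\lesssim g$ or $f=O(g)$ for inequalities with absolute, effectively computable constants. Assume $D\ge2$, and let $n$ be the number of vertices. The following standard facts are in [BCN, §4.1].

The $b_l$ are nonincreasing, the $c_l$ are nondecreasing, and $c_i\le b_j$ if $i+j\le D$. Let $A$ be the adjacency matrix. The distance-$l$ matrix is $A_l=v_l(A)$, where $v_l$ is a polynomial of degree $l$. Put $k_l=v_l(k)$ and $u_l=v_l/k_l$. Then $k_{l+1}/k_l=b_l/c_{l+1}$, and
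$$\theta u_l=c_lu_{l-1}+a_lu_l+b_lu_{l+1},\qquad \theta v_l=b_{l-1}v_{l-1}+a_lv_l+c_{l+1}v_{l+1}.$$

Let $J$ be the symmetric tridiagonal matrix indexed by $0,\dots,D$ with $J_{ll}=a_l$ and $J_{l-1,l}=\sqrt{b_{l-1}c_l}$. Its eigenvalues are the distinct eigenvalues $k=\theta_0>\dots>\theta_D$ of $A$. If $J_r$ is its principal submatrix on $0,\dots,r-1$, then
$$P_r(\theta):=\det(\theta-J_r)=c_1\cdots c_r\,v_r(\theta).$$

Let $n\mu(\theta)$ be the multiplicity of an eigenvalue $\theta$ of $A$. The orthogonal projection $E_\theta$ onto its eigenspace has $(x,y)$-entry $\mu(\theta)u_{d(x,y)}(\theta)$. Moreover,
$$\sum_\theta\mu(\theta)u_i(\theta)v_j(\theta)=\delta_{ij},\qquad \frac1{\mu(\theta)}=\sum_{l=0}^D\frac{v_l(\theta)^2}{k_l}.\tag{1}$$
The algebraic conjugates of an eigenvalue are eigenvalues of the same multiplicity.

We call $1,\dots,D-1$ the *sites*, and $(c_l,a_l,b_l)$ the *column* of the site $l$. A *run* is the set of all sites with a given column. Runs are intervals, and there are at most $2k$ of them. We use two further published facts.

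* **(F1)** If $i>h$ and $2i\le D-1$, then $i$ and $2i$ lie in different runs. This is Ivanov's theorem [I]; see also [BCN, §5.9].
* **(F2)** If $c_j\ge2$ and $4j\le D$, then $c_{4j}\ge2c_j$.

For (F2), [BHK] proves that $c_{2l}>c_l$ whenever $c_l\ge2$ and $2l\le D$. Hence $c_i>c_{i-1}$ for some $i\in(2j,4j]$. Koolen [K] proved that $c_i>c_{i-1}$ implies $c_i\ge c_j+c_{i-j}$ for $0<j<i$, and (F2) follows.

For a site $l$ put
$$e_l=\sqrt{b_lc_l},\qquad R_l=a_l+2e_l=k-(\sqrt{b_l}-\sqrt{c_l})^2\in(0,k].$$
The $R_l$ are the "right guide points" of [BDKM].

For real $\theta$ define the quadratic form
$$\Phi_l(\alpha,\beta)=c_l\alpha^2-(\theta-a_l)\alpha\beta+b_l\beta^2.$$
With all $u_j$ evaluated at $\theta$, we have
$$b_l\,\Phi_l(u_l,u_{l+1})=c_l\,\Phi_l(u_{l-1},u_l),\tag{2}$$
because both sides equal $b_lc_l(u_l^2-u_{l-1}u_{l+1})$.

**Lemma 2.** *Let $l$ be a site, $0<\tau\le1$, and $t\ge a_l+b_l\tau+c_l/\tau$. Then $u_{j+1}(t)\ge\tau u_j(t)>0$ for $0\le j\le l$. In particular, if $c_l\le b_l$, this holds with $\tau=\sqrt{c_l/b_l}$ for every $t\ge R_l$, so all zeros of $v_1,\dots,v_{l+1}$ are less than $R_l$.*

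*Proof.* The quantity $a_j+b_j\tau+c_j/\tau=k-(1-\tau)(b_j-c_j/\tau)$ is nondecreasing in $j$. By induction, $b_ju_{j+1}\ge(t-a_j-c_j/\tau)u_j\ge b_j\tau u_j$. ∎

For positive integers with $b\ge b'\ge4c'\ge4c$, we have
$$(\sqrt b-\sqrt c)^2-(\sqrt{b'}-\sqrt{c'})^2\ge\tfrac12(b-b')+\tfrac12\sqrt{b'/c'}\,(c'-c).\tag{3}$$
Indeed, the left side is $(\sqrt b-\sqrt{b'})+(\sqrt{c'}-\sqrt c)$ multiplied by a number that is at least $\frac12(\sqrt b+\sqrt{b'})\ge\sqrt{b'}$.

The sites with $b_l\ge4c_l$ form an interval $[1,m]$, where $m=0$ if there are none. For $1\le l\le j\le m$ we have $2\le e_j\le k/2$, and (3) gives the following.

* **(G1)** $R_l\le R_j$, and $R_j-R_l\ge\frac12$ if the two columns differ.
* **(G2)** If $c_j\ge2c_l$, then $R_j-R_l\ge e_j/4$.
* **(G3)** If $R_j-R_l\le e_j/4$, then $c_l\ge c_j/2$ and $b_l\le2b_j$. Hence $e_j/2\le e_l\le2e_j$ and $b_l/c_l\le4b_j/c_j$.
* **(G4)** $0<R_j-a_l\le 2e_j+b_l-b_j\le2e_j+2(R_j-R_l)$.

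**Lemma 3.** $D\lesssim m+h$.

*Proof.* Let $j=\max(m,h)+1$ and suppose that $D\ge136j$. By (F1), the sites $j,2j,4j,8j$ have four different columns, all with $b<4c$. At most three such columns have $c=1$, so $c_{8j}\ge2$. By (F2), $c_{128j}\ge4c_{8j}>b_{8j}$. This contradicts $128j+8j\le D$. ∎

## 3. The run inequality

**Theorem 4.** *Let $L\ge1$, and suppose that $i-1,i,\dots,i+2L-1$ are sites in one run. Let $1\le r\le D$, and let $t$ be larger than all zeros of $v_r$, with*
$$t\le a_i+2e_i\cos\frac{\pi}{L+1}.$$
*Then for every closed interval $I\subseteq[-k,k]$ of length $10^{-3}$,*
$$v_r(t)\le(kD)^{O(1)}\max(1,b_i/c_i)^{L/2}\,\max_I|v_i|.$$

The upper bound required of $t$ holds whenever $t\le R_i-\pi^2e_i/L^2$.

*Proof.* Write $(c,a,b)$ for the column of the run. Fix vertices $x,y$ at distance $i$. Let $X$ be the component containing $x$ of the subgraph induced on $\{x':i\le d(x',y)<i+L\}$. Let $Y$ be the component containing $y$ of the subgraph induced on $\{y':i\le d(x,y')<i+L\}$. Put
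$$X_l=\{x'\in X:d(x',y)=i+l\},\qquad Y_l=\{y'\in Y:d(x,y')=i+l\}.$$

*Step 1: every vertex of $X_0$ is at distance $i$ from every vertex of $Y_0$.*

We begin with a counting observation of the kind used in Ivanov's theorem. Let $p\sim p'$ and $w\sim w'$, and suppose that the four distances between $\{p,p'\}$ and $\{w,w'\}$ lie in the run. We claim that
$$d(p,w)+d(p',w')=d(p,w')+d(p',w).\tag{4}$$
This is clear if the four distances are equal. Otherwise, by symmetry, we may assume $d(p,w)=j$ and $d(p',w)=j+1$.

A neighbour of $w$ that is closer than $w$ to $p$ is also closer to $p'$. The converse holds because $c_j=c_{j+1}$. A neighbour of $w$ that is farther than $w$ from $p'$ is also farther from $p$. The converse holds because $b_j=b_{j+1}$. So moving from $w$ to $w'$ changes the distances to $p$ and $p'$ equally, which is (4).

Take paths $x=x_0,x_1,\dots$ in $X$ and $y=y_0,y_1,\dots$ in $Y$. Induction on $\alpha+\beta$ gives
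$$d(x_\alpha,y_\beta)=d(x_\alpha,y)+d(x,y_\beta)-i.$$
Indeed, in the inductive step three of the distances in (4) are known to lie in $[i,i+2L-2]$. The fourth therefore lies in the run, and (4) applies. This proves Step 1.

*Step 2: $X_0$ and $Y_0$ are large.*

A vertex of $Y_l$ has $a$ neighbours in $Y_l$, has $c$ in $Y_{l-1}$ if $l\ge1$, and has $b$ in $Y_{l+1}$ if $l\le L-2$. Thus $|Y_l|=(b/c)^l|Y_0|$. Put $\varphi=\pi/(L+1)$, and define a nonnegative vector $F$ by
$$F=(c/b)^{l/2}\,\frac{\sin(l+1)\varphi}{\sin\varphi}\ \text{ on }Y_l\quad(0\le l<L),\qquad F=0\ \text{ outside }Y.$$
On $Y$ we have $AF=(a+2\sqrt{bc}\cos\varphi)F$, and outside $Y$ we have $AF\ge0$. So $(A-t)F\ge0$ entrywise.

Replacing $t$ by a variable $z$ in $\det(t-J_r)$, one diagonal entry at a time, gives
$$P_r(z)-P_r(t)=(z-t)\sum_{l=0}^{r-1}\pi_lP_l(z).$$
Here $\pi_l$ is the principal minor of $t-J_r$ on $l+1,\dots,r-1$, with $\pi_{r-1}=1$. These minors are positive, because $t-J_r$ is positive definite. Each matrix $P_l(A)=c_1\cdots c_lA_l$ is entrywise nonnegative.

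Substituting $A$ for $z$ and applying both sides to $F$, we obtain $A_rF\ge v_r(t)F$. Since $F(y)=1$,
$$v_r(t)\le(A_rF)(y)\le\sum_wF(w)\le L^2\max(1,b/c)^{L/2}\,|Y_0|.\tag{5}$$
By symmetry the same bound holds with $X_0$ in place of $Y_0$.

*Step 3: $X_0$ and $Y_0$ are small.*

Let $\zeta\in\mathbb C$ have the midpoint of $I$ as its real part, and have imaginary part $\eta=1/(2000D)$. By Step 1, all entries of $(\zeta-A)^{-1}$ on $X_0\times Y_0$ are equal to
$$g=\sum_\theta\frac{\mu(\theta)u_i(\theta)}{\zeta-\theta}.$$
The operator norm of $(\zeta-A)^{-1}$ is at most $1/\eta$, so $|g|\sqrt{|X_0||Y_0|}\le1/\eta$.

The polynomial $(v_i(\zeta)-v_i(\theta))/(\zeta-\theta)$ in $\theta$ has degree less than $i$. By (1),
$$v_i(\zeta)\,g=\sum_\theta\frac{\mu(\theta)u_i(\theta)v_i(\theta)}{\zeta-\theta}.$$
The numerators are nonnegative and sum to $1$. Taking imaginary parts gives $|v_i(\zeta)g|\ge\eta/(5k^2)$. Therefore
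$$\sqrt{|X_0||Y_0|}\le5k^2\eta^{-2}|v_i(\zeta)|.\tag{6}$$

By Bernstein's classical growth inequality, a polynomial $P$ of degree at most $D$ satisfies
$$|P(s\sqrt{-1})|\le\big(s+\sqrt{1+s^2}\big)^D\max_{[-1,1]}|P|\qquad(s>0).$$
Rescaling $I$ to $[-1,1]$ and taking $s=1/D$ gives $|v_i(\zeta)|\le3\max_I|v_i|$. Together with (5), (6) and $L\le D$, this proves the theorem. ∎

## 4. The diameter is $O(k+h)$

**Proposition 5.** *There is an absolute constant $C_1$ with the following property. Let $1\le j\le m$, $e=e_j$, and $\frac1{100}\le\omega\le\Delta\le e/16$. Suppose that at least $C_1\sqrt{e\omega}$ sites $l\le j$ satisfy $R_l\ge R_j-\omega$. Then*
$$\Delta\sum_{\substack{1\le l\le j\\R_l\le R_j-4\Delta}}\frac1{R_j-a_l}\ \lesssim\ \sqrt{e\omega}\,\log\frac ke+\log(kD).$$

*Proof.* Assume that the sum is nonempty. All sites in this proof lie in $[1,m]$.

By (G1), we can choose a point $t\in[R_j-2\omega,R_j-\omega]$ and a closed interval $I\subseteq[R_j-4\Delta,R_j-3\Delta]$ of length $10^{-3}$, both at distance at least $10^{-3}$ from every $R_l$. Let $r$ be the first site with $R_r>\max I$, and let $s$ be the first site with $R_s>t$. Then $2\le r\le s$ and $I\subseteq(R_{r-1},k]$. Property (G3) applies to the column of every site $l\ge r$ with $R_l\le R_j$. In particular, these sites satisfy $b_l/c_l\le4(k/e)^2\le(k/e)^4$.

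*Choosing a run.* To each run with $t<R_l\le R_j$ assign the integer
$$L=\Big\lceil\pi\sqrt{e_l/(R_l-t)}\,\Big\rceil.$$
The numbers $R_l-t$ for these runs are $\frac12$-separated and lie in $[10^{-3},2\omega]$. So the sum of $2L+1$ over these runs is $O(\sqrt{e\omega})$.

If $C_1$ is large, one of these runs has at least $2L+1$ sites. Take the first such run, and let $i-1$ be its first site. Then $i-s+L\lesssim\sqrt{e\omega}$. By Lemma 2, $t$ exceeds the zeros of $v_s$. Theorem 4 and the bound $k_i/k_s\le(k/e)^{4(i-s)}$ now give a point $\theta\in I$ with
$$u_s(t)\le(kD)^{O(1)}(k/e)^{O(\sqrt{e\omega})}\,|u_i(\theta)|.\tag{7}$$

*Comparing both sides with $u_r$.* Put $\Pi=\prod_{r\le l<s}\sqrt{c_l/b_l}$. Lemma 2 gives
$$u_s(t)\ge\Pi\,u_r(t).\tag{8}$$

We bound $u_i(\theta)$ by the classical method of Turán determinants. For $r\le l\le i$ we have $10^{-3}\le R_l-\theta\le e/4\le e_l$. In particular $\theta\ge a_l$. Put $Q=c_l\alpha^2+b_l\beta^2$. Since $|\alpha\beta|\le Q/(2e_l)$,
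$$\Phi_l(\alpha,\beta)\ge\frac{R_l-\theta}{2e_l}\,Q.\tag{9}$$
For $r\le l<i$,
$$\begin{aligned}\Phi_{l+1}-\Phi_l&=(c_{l+1}-c_l)(\alpha^2-\alpha\beta)+(b_l-b_{l+1})(\alpha\beta-\beta^2)\\&\le\Big(\frac{2(c_{l+1}-c_l)}{c_l}+\frac{b_l-b_{l+1}}{2e_l}\Big)Q.\end{aligned}$$
Using (9), (3) and $b_l/c_l\le4b_j/c_j\le4b_{l+1}/c_{l+1}$, we obtain
$$\Phi_{l+1}\le\Big(1+16\,\frac{R_{l+1}-R_l}{R_l-\theta}\Big)\Phi_l\le\Big(\frac{R_{l+1}-\theta}{R_l-\theta}\Big)^{16}\Phi_l.$$
The factors telescope. By (2) and $c_l\le b_l$,
$$\Phi_i(u_{i-1},u_i)\le k^{O(1)}\,\Pi^2\,\Phi_r(u_{r-1},u_r).$$
Lemma 2 gives $0<u_{r-1}(\theta)\le\sqrt k\,u_r(\theta)$. So (9) yields
$$|u_i(\theta)|\le k^{O(1)}\,\Pi\,u_r(\theta).\tag{10}$$

*Conclusion.* By (7), (8) and (10),
$$\log\frac{u_r(t)}{u_r(\theta)}\lesssim\sqrt{e\omega}\log\frac ke+\log(kD).$$
A positive definite matrix $B$ satisfies $(B^{-1})_{ll}\ge1/B_{ll}$. Since $t-\theta\ge\Delta$, we also have
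$$\log\frac{u_r(t)}{u_r(\theta)}=\int_\theta^t\operatorname{tr}\,(z-J_r)^{-1}\,dz\ge\Delta\sum_{l=1}^{r-1}\frac1{R_j-a_l}.$$
The last sum includes all the terms in the statement. ∎

**Theorem 6.** $D\lesssim k+h$.

*Proof.* By Lemma 3 it suffices to refute $m\ge\Lambda(k+h)$, where $\Lambda$ is a sufficiently large absolute constant. Assume this inequality. The implied constants below do not depend on $\Lambda$. Lemma 3 gives $\log(kD)\lesssim\log m$.

*Step 1.* Let $m/20\le i\le m$ and $p=\lfloor i/8\rfloor$. We claim that
$$R_i-a_l=(R_i-R_l)+2e_l>3\sqrt k\quad\text{for some }l\in[p,i].\tag{11}$$
Suppose not. By (G1), the interval $[4p,i]$ meets $O(\sqrt k)$ runs. One of them has $\gtrsim m/\sqrt k\ge\Lambda\sqrt k$ sites in this interval. Let $j$ be the last of these sites. Since $e_j\lesssim\sqrt k$, Proposition 5 applies with $\omega=\Delta=\frac1{100}$.

By (F1) and (G1), each $l\in[p,2p]$ has $R_l\le R_j-\frac12$. Each therefore contributes at least $1/(3\sqrt k)$ to the sum. Thus
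$$m/\sqrt k\lesssim k^{1/4}\log k+\log m\lesssim\sqrt m,$$
which is false for large $\Lambda$. This proves (11).

Put $m'=\lfloor m/8\rfloor$. Taking $i=m$ in (11) gives $l\in[m',m]$ with $b_l+c_l=k-a_l>3\sqrt k$. Hence $b_{m'}\ge\sqrt k$, and
$$e_j\ge k^{1/4}\qquad(1\le j\le m').\tag{12}$$
We also have
$$R_i-R_{\lfloor i/8\rfloor}\ge e_i/4\qquad(m/20\le i\le m).\tag{13}$$
If $c_i=1$, this follows from (11), because $e_l\le\sqrt k$ for all $l\le i$. If $c_i\ge2$, then $c_i\ge2c_p$, trivially when $c_p=1$ and by (F2) otherwise. So (G2) applies.

*Step 2.* Let $\sigma=2k/m'$, and choose $j\in[1,m']$ minimising $R_j-\sigma j$. Comparison with $m'$ gives $\sigma(m'-j)\le k$, so $j\ge m'/2\ge m/20$. Minimality also gives
$$R_j-R_{j-\nu}\le\sigma\nu\qquad(0\le\nu<j).\tag{14}$$
Put $e=e_j$ and $\Delta=e/64$. Let $N$ be the number of sites $l\le j$ with $R_l>R_j-4\Delta$. In each of the following two cases we prove
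$$em/k\lesssim e+\log m.\tag{15}$$

*Case 1: $N\le j\sqrt{e/k}$.* By (14), at least $\Delta/\sigma\gtrsim\Lambda e$ sites $l\le j$ have $R_l\ge R_j-\Delta$. So Proposition 5 applies with $\omega=\Delta$.

For $j\sqrt{e/k}\le\nu<j$, the site $j-\nu$ occurs in its sum, and $\sigma\nu\ge\sqrt{ek}\ge e$. By (G4) and (14), the corresponding term is at least $1/(4\sigma\nu)$. Since $k/e\ge2$ and $j\sqrt{e/k}$ is large, the sum is $\gtrsim\sigma^{-1}\log(k/e)$. Therefore
$$\frac{em}k\log\frac ke\lesssim e\log\frac ke+\log m,$$
which implies (15).

*Case 2: $N>j\sqrt{e/k}$.* Put $\omega=\max(\frac1{100},\Delta e/k)\le\Delta$. Cover $(R_j-4\Delta,R_j]$ by $O(e/\omega)$ intervals of length $\omega$. One of them contains $R_l$ for
$$\gtrsim N\omega/e\gtrsim(j/k)\sqrt{e\omega}\gtrsim\Lambda\sqrt{e\omega}$$
of the $N$ sites. Let $j'$ be the last of these. By (G3), $e/2\le e_{j'}\le2e$, so Proposition 5 applies to $j',\omega,\Delta$.

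By (13), every site $l\le j/8$ has $R_l\le R_j-16\Delta\le R_{j'}-4\Delta$. Each contributes at least $1/k$ to the sum. Hence
$$em/k\lesssim\big(\sqrt e+e\sqrt{e/k}\big)\log(2k/e)+\log m.$$
By (12), this implies (15).

Finally, (15) and (12) give $m/k\lesssim1+\log(m/k)$. This is false for large $\Lambda$. ∎

## 5. Arrays consisting mostly of head and tail

From now on assume $h\ge2$, and write $a=a_1$ and $q=b_1$, so that $k=q+a+1$. Since $c_2=1$, each vertex neighbourhood is a disjoint union of cliques of size $a+1$. So $q$ is a positive multiple of $a+1$. Hence $q\ge k/2$, and in particular $q\ge2$.

Call a site *plain* if its column is $(1,a,q)$ or $(q,a,1)$. By monotonicity, the non-plain sites form an interval, possibly empty, immediately after the site $h$. Let $M-1$ be their number.

The next result is a quantitative version of theorems of Bannai and Ito [BI] and of Bang, Koolen and Moulton [BKM]. The comparison of conjugate eigenvalues near the edge of the spectrum goes back to Bannai and Ito. The discriminant argument goes back to Schur and Fekete, and a version of it appears in [BDKM].

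**Proposition 7.** $h\lesssim M\log k$.

*Proof.* We may assume $h\ge\max(M,400)$. Sites $l\le D/2$ have $c_l\le b_l$, so $\lfloor D/2\rfloor\le h+M-1$. Thus $D+1\le4h$. Put $\xi(\theta)=(\theta-a)/\sqrt q$.

Define polynomials $U_j$ by $U_j(2\cos\varphi)=\sin j\varphi/\sin\varphi$. Since $U_{100}(2)=100$, we can fix an absolute constant $\varepsilon\in(0,1)$ such that $U_{100}\ge50$ on $[2-\varepsilon,2]$.

*Step 1: all but $O(M\log k)$ eigenvalues $\theta$ satisfy $|\xi(\theta)|\le2$ and have a conjugate $\theta'$ with $\xi(\theta')>2-\varepsilon$.* Here $\theta'=\theta$ is allowed.

The eigenvalues of $B=(J-a)/\sqrt q$ are the numbers $\xi(\theta)$. With at most $M'=M+5$ exceptions, each row of $B$ has the entries $1,0,1$ centred on the diagonal. Deleting the exceptional rows and the corresponding columns leaves a direct sum of adjacency matrices of paths. By interlacing, at most $2M'$ eigenvalues of $B$ lie outside $[-2,2]$.

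The entries of $J$ are algebraic integers. So, with $\lambda=q^{M'/2}$, the polynomial $\lambda\det(z-B)$ has algebraic integer coefficients. By Gauss's lemma for algebraic integers, $\lambda$ times the product of any subset of its roots is an algebraic integer.

Let $S$ be the set of eigenvalues of $\Gamma$ all of whose conjugates have $\xi\le2-\varepsilon$. Put $N=|S|$. We must show $N\lesssim M\log k$, so assume $N\ge4M'$. Let $V$ be the Vandermonde determinant of the numbers $\xi(\theta)$ for $\theta\in S$.

This determinant has degree $N-1$ in each variable, so $\lambda^{N-1}V$ is an algebraic integer. Its square is a nonzero rational number, because $S$ is closed under conjugation. Therefore
$$|V|\ge\lambda^{-(N-1)}\ge k^{-O(MN)}.$$

On the other hand, $N_0\ge N-2M'\ge N/2$ of these numbers lie in $[-2,2-\varepsilon]$. Put $\gamma=1-\varepsilon/4$. The monic Chebyshev polynomial of degree $l$ for this interval is bounded there by $2\gamma^l$. Write the Vandermonde determinant of the $N_0$ points in this basis and apply Hadamard's inequality. Bounding each remaining factor of $V$ by $2k$, we get
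$$|V|\le(2\sqrt{N_0})^{N_0}\,\gamma^{N_0(N_0-1)/2}\,(2k)^{2M'N}.$$
The two bounds give $N\lesssim M\log k+\log N$. This proves Step 1.

*Step 2: multiplicities.*

Put $p_l=v_l/\sqrt{k_l}$ and $W=\sum_{l=1}^hp_l^2$. By (1), $\mu(\theta)\le1/W(\theta)$. For $2\le l<h$ we have $p_{l-1}+p_{l+1}=\xi p_l$. Define
$$T(\theta)=p_1^2-\xi p_1p_2+p_2^2=p_1^2-\sqrt{k/q}\;p_2=\frac{(k-\theta)(k+(a+1)\theta)}{kq}.$$
By orthogonality, $\sum_\theta\mu(\theta)T(\theta)=1$.

The recurrence gives the polynomial identity
$$p_l^2-p_{l-j}p_{l+j}=U_j(\xi)^2\,T\qquad(j<l\le h-j).$$
To check it, take $\xi=2\cos\varphi$ with $0<\varphi<\pi$ and write $p_l=\rho\sin(l\varphi+\psi)$. Both sides then equal $\rho^2\sin^2j\varphi$. Summing over $l$ gives, for all real $\theta$,
$$(h-2j)\,U_j(\xi)^2\,|T|\le2W.\tag{16}$$
Taking $j=1$ shows that $\mu(\theta)|T(\theta)|\le2/(h-2)$ for every eigenvalue.

Let $T_0$ be the maximum of $T$ on $|\xi|\le2$. The two factors in the numerator of $T$ are
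$$q+1-\sqrt q\,\xi\qquad\text{and}\qquad q+(a+1)^2+(a+1)\sqrt q\,\xi.$$
On $[-2,2]$ the first varies by a factor of at most $\big(\frac{\sqrt q+1}{\sqrt q-1}\big)^2<34$. On $[1,2]$ the second is at least $\frac34$ of its value at $\xi=2$. So $T\ge T_0/50$ for $1\le\xi\le2$.

Now (16) with $j=100$ gives $W\ge12hT_0$ for $2-\varepsilon\le\xi\le2$. The same bound holds for $\xi>2$, because $W$ is increasing there by Lemma 2.

If $\theta$ and $\theta'$ are as in Step 1, then $\mu(\theta)T(\theta)\le\mu(\theta')T_0\le1/(12h)$. Hence
$$1=\sum_\theta\mu(\theta)T(\theta)\le\frac{4h}{12h}+\frac{O(M\log k)}{h-2},$$
and the proposition follows. ∎

## 6. The head is $O(k)$

**Theorem 8.** $h\lesssim k$.

*Proof.* Suppose that $h\ge\Lambda k$, where $\Lambda$ is a large absolute constant that is chosen last. By Theorem 6, $D\lesssim h$.

For a site $l$ put
$$\delta_l=R_l-R_1=(\sqrt q-1)^2-(\sqrt{b_l}-\sqrt{c_l})^2.$$
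Since $1\le b_l,c_l\le q$, we have $0\le\delta_l\le k$, with $\delta_l=0$ exactly for plain sites. Also $a_l\ge k-q-\min(b_l,c_l)\ge a-e_l$. As $\delta_l=a_l-a+2e_l-2\sqrt q$, it follows that
$$e_l\le\delta_l+2\sqrt q,\qquad|a_l-a|\le\delta_l+2\sqrt q.\tag{17}$$

For a non-plain site put
$$L_l=\Big\lceil\pi\sqrt{2e_l/\delta_l}\,\Big\rceil\lesssim1+k^{1/4}\delta_l^{-1/2}.$$
Call a non-plain site $i$ *deep* if $i-1,\dots,i+2L_i-1$ lie in one run, and *shallow* otherwise. The run of a non-plain site $l$ has at most $2L_l$ shallow sites.

Call a run *unbalanced* if it is non-plain and $\max(b_l,c_l)\ge4\min(b_l,c_l)$. By (3), the values $\delta_l$ of the unbalanced runs with $b_l>c_l$ are at least $\frac12$ and are $\frac12$-separated. Interchanging $b$ and $c$ gives the same for those with $c_l>b_l$. So for $x\ge\frac12$,
$$\sum_{\text{unbalanced runs with }\delta_l\le x}L_l\ \lesssim\ x+k^{1/4}\sqrt x.\tag{18}$$

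*Step 1: the run inequality at a deep site.*

Let $i$ be deep. Put $t=R_1+\delta_i/2$ and $I=[a,a+10^{-3}]$. Define $z\in(1,\sqrt q\,]$ by $t=a+\sqrt q\,(z+1/z)$. Then $(z-1)^2/z=\delta_i/(2\sqrt q)$, so
$$z\ge1+w/2,\qquad\text{where }w=\sqrt{\delta_i}\,/k^{1/4}.$$
By Lemma 2, $t$ exceeds the zeros of $v_h$. The same lemma with $\tau=z/\sqrt q$ gives $v_h(t)\ge q^{h/2}z^h$. Theorem 4 with $r=h$ therefore yields
$$(1+w/2)^h\le h^{O(1)}\max(1,b_i/c_i)^{L_i/2}\,q^{-h/2}\max_I|v_i|.\tag{19}$$

For $\theta\in I$ we have $\Phi_1(\alpha,\beta)\ge\frac12(\alpha^2+q\beta^2)$. By (2), $\Phi_1(u_{h-1},u_h)=q^{1-h}\Phi_1(u_0,u_1)$. Hence
$$|v_{h-1}|,\ |v_h|\le k^{O(1)}q^{h/2}\quad\text{on }I.\tag{20}$$
The recurrence gives $|v_{l+1}|\le3k\max(|v_l|,|v_{l-1}|)$ on $I$. So (19) implies
$$h\log(1+w/2)\lesssim(i-h+L_i)\log k+\log h.\tag{21}$$

*Step 2: bounded valency.*

Let $k_0$ be an absolute constant, large enough for Steps 3 to 6, and suppose that $k<k_0$. Only finitely many columns are possible. So the numbers $L_l$ and $1/\delta_l$ for non-plain sites, and the number of shallow sites, are bounded in terms of $k_0$.

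If there is a deep site, then (21) at the first one bounds $h$ in terms of $k_0$. If there is none, Proposition 7 does so. Either way we have a contradiction for large $\Lambda$.

From now on $k\ge k_0$. In particular $q\ge4$, so $h\le m$.

*Step 3: no site in $(h,m]$ is deep.*

All runs in $(h,m]$ are unbalanced. Suppose that $i$ is the first deep site there. By (18) with $x=\delta_i$,
$$i-h+L_i\lesssim\sqrt k\,(w+w^2).$$
Here $k^{-1/4}\lesssim w\le k^{1/4}$. The function $(w+w^2)/\log(1+w/2)$ is increasing, so it is $O(\sqrt k/\log k)$ in this range. Thus (21) gives $h\lesssim k+k^{1/4}\log h$, which is false for large $\Lambda$.

So all sites in $(h,m]$ are shallow. By (18), $m\le h+O(k)$.

*Step 4: $\theta_1\le R_1+O(K)$, where $K=k^{4/5}$.*

We may assume $\theta_1>R_1$. We bound its multiplicity by the argument behind Terwilliger's tree bound [T1].

A path $x_0,x_1,\dots$ of length at most $h$, in which $d(x_{l-1},x_{l+1})=2$ for all $l$, is a geodesic. Indeed, suppose $x_0,\dots,x_l$ is a geodesic, with $1\le l<h$. The $q$ neighbours of $x_l$ at distance $l+1$ from $x_0$ are at distance $2$ from $x_{l-1}$. There are only $q$ neighbours of the latter kind, so $d(x_0,x_{l+1})=l+1$.

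Fix a vertex $o$ and put $r=\lfloor h/2\rfloor$. Geodesics of length at most $h$ are unique. For each vertex $p$ at distance $r-1$ from $o$, choose two distinct neighbours $y_p,y'_p$ at distance $r$ from $o$.

Let $p\ne\tilde p$, and let $o'$ be the last common vertex of the geodesics from $o$ to $p$ and to $\tilde p$. Join either chosen neighbour of $p$ to either chosen neighbour of $\tilde p$ along these geodesics through $o'$. Omit $o'$ if its two neighbours on this path are adjacent. Since $c_2=1$, the resulting path satisfies the condition above, so it is a geodesic. Its length is the same for all four choices.

It follows that the vectors $E_{\theta_1}(\mathbf 1_{y_p}-\mathbf 1_{y'_p})$ are pairwise orthogonal. They are nonzero, because $u_1$ and $u_2$ are strictly increasing on $[R_1,k]$ and so are less than $1$ at $\theta_1$. Therefore
$$n\mu(\theta_1)\ge k_{r-1}\ge(k/2)^{h/2-2}.$$

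Since $k_{l+1}<4k_l$ for $l>m$, Step 3 gives
$$n\le(D+1)\,k^{m+1}4^D\le2^{O(h)}k^{h+O(k)}.$$
The polynomial $v_h$ is monic, with all zeros below $R_1$. By (1),
$$(\theta_1-R_1)^{2h}\le v_h(\theta_1)^2\le\frac{k_h}{\mu(\theta_1)}\le2^{O(h)}k^{3h/2+O(k)}.$$
Thus $\theta_1-R_1\lesssim k^{3/4+O(1/\Lambda)}\le K$ for large $\Lambda$.

*Step 5: there are $O(K)$ shallow sites.*

Call a site $l$ *smooth* if $4\le l\le D-4$ and
$$(b_{l-3}-b_{l+3})+(c_{l+3}-c_{l-3})\le\sqrt k.$$
By monotonicity, all but $O(\sqrt k)$ sites are smooth.

Let $l$ be smooth. In the principal submatrix of $J$ on $[l-3,l+3]$, the diagonal entries are $a_l+O(\sqrt k)$, and the entries next to the diagonal are $e_l+O(k^{3/4})$. Deleting row and column $l$ leaves a direct sum of two $3\times3$ blocks. Each block has an eigenvalue $a_l+\sqrt2\,e_l+O(k^{3/4})$. Interlacing and (17) give
$$\theta_1\ge a_l+\sqrt2\,e_l-O(k^{3/4})\ge R_1+(\sqrt2-1)\delta_l-O(k^{3/4}).$$
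By Step 4 and (17), every smooth site therefore satisfies
$$\delta_l,\quad e_l,\quad|a_l-a|,\quad\sqrt{b_{l-1}c_l}\ \lesssim\ K.\tag{22}$$

In particular, $\min(b_l,c_l)\lesssim K$ and $b_l+c_l=k-a_l\ge k/2-O(K)$. As $k\ge k_0$, this gives
$$\max(b_l,c_l)\ge k/4\ge4\min(b_l,c_l).$$
So every smooth non-plain site lies in an unbalanced run with $\delta_l\lesssim K$, and every smooth site $l>m$ has $c_l\ge k/4\ge b_l$.

By (18) and the count of non-smooth sites, there are $O(K)$ shallow sites. By Step 3, $m-h\lesssim K$.

*Step 6: there are $O(K+\log h)$ deep sites.*

Let $i$ be smooth and deep. By Step 3, $i>m$, so $b_i\le c_i$. Put
$$Q_l=\max_I\max(|P_l|,\,K|P_{l-1}|).$$
The recurrence $P_{l+1}=(\theta-a_l)P_l-b_{l-1}c_lP_{l-1}$ gives $Q_{l+1}\le k^{O(1)}Q_l$ for every site $l$. For smooth $l$, (22) improves this to $Q_{l+1}\le C_2KQ_l$, with an absolute constant $C_2$. By (20), $Q_h\le k^{O(1)}q^{h/2}$.

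All but $O(K)$ sites $l>h$ are smooth and have $c_l\ge k/4$. Since $v_i=P_i/(c_{h+1}\cdots c_i)$, we obtain
$$q^{-h/2}\max_I|v_i|\le k^{O(K)}(4C_2K/k)^{i-h}\le k^{O(K)-(i-h)/10},$$
where the last step uses $k\ge k_0$. The left side of (19) is at least $1$, so $i-h\lesssim K+\log h$. Adding the non-smooth sites proves Step 6.

Steps 5 and 6 give $M\lesssim k^{4/5}+\log h$. By Proposition 7,
$$h\lesssim(k^{4/5}+\log h)\log k\lesssim k+(\log h)^2.$$
This contradicts $h\ge\Lambda k$ for large $\Lambda$. ∎

**Proof of Theorem 1.** By Theorems 6 and 8, $D\lesssim k+h\lesssim k$. ∎

The argument does not decide whether $D\le2k+2$ always holds. Nor does it settle Suzuki's conjecture that $h$ is bounded by an absolute constant [DKT, §18.7].
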